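\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sH}{\mathsf H}
\newcommand{\cD}{\mathcal D}
\newcommand{\bJ}{\mathbf J}
\newcommand{\su}{\mathfrak{su}(2)}

\begin{document}

\title{Graphs, loops, and the four-state Potts model on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limiting distribution of the topological type of the clusters in the critical four-state Potts model on square-tiled surfaces of every genus $g\geq 2$. The expected product of the traces of a flat $SU(2)$ connection along the cluster boundaries converges to a normalized sum, over spin structures, of determinants of twisted Cauchy-Riemann operators. This formula determines the limiting probability of each isotopy class of multicurves, and shows that it depends only on the complex structure of the surface. As a consequence we obtain the scaling limit of Krushkal's polynomial of graphs on surfaces at the four-state critical point.
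\end{abstract}

\maketitle

\section{Introduction}

The partition function of the $Q$-state Potts model on a graph $G$ is a sum over spanning subgraphs $H\subset G$, and up to normalization it is the Tutte polynomial. When $G$ lies on a closed orientable surface $\Sigma$, each $H$ also has a topological type. With the Potts model on surfaces in mind, V. Krushkal \cite{Kr} recorded this information in the polynomial
\begin{equation}\label{Ptilde}
\widetilde P_G(X,Y)=\sum_{H\subset G}[V(H)]\;X^{c(H)-c(G)}\;Y^{k(H)}.
\end{equation}
Here $c$ is the number of components, $V(H)$ is the image of $H_1(H)$ in $H_1(\Sigma)$, and $k(H)$ is the rank of the kernel. His polynomial $P_G(X,Y,A,B)$ is obtained by replacing the formal variable $[V(H)]$ with $A^{s(H)/2}B^{s^\perp(H)/2}$, where the exponents are the genera of a regular neighborhood of $H$ and of its complement.

For statistical mechanics, the central question about these invariants is their behavior at the critical point $X=Y=\sqrt Q$ as the graph is refined. On the torus an answer was predicted in \cite{DSZ, Pi, Ar}. For percolation, R. Langlands, P. Pouliot and Y. Saint-Aubin \cite{LPS} proposed that the law of $V(H)$ has a conformally invariant limit on every compact Riemann surface. The computation on the torus depends on the fact that disjoint essential loops are parallel, so that their law can be read from the winding numbers of a height function. In higher genus this is no longer possible. For example, winding numbers do not see separating loops, which affect the exponents of $A$ and $B$.

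In this paper we answer the question for $Q=4$ in every genus $g\geq2$. Let $G_n$ be the square lattice of mesh of order $1/n$ on a square-tiled surface $\Sigma$. Let $S(H)$ be the collection of loops bounding a regular neighborhood of $H$, and give each loop the weight $\sqrt Q=2$. We prove that for every $\rho\colon\pi_1(\Sigma)\to SU(2)$,
\begin{equation}\label{main}
\lim_{n\to\infty}\ \mathbb E_n\prod_{\ell\in S(H)}\frac{\tr\rho(\ell)}2\;=\;
\frac{\sum_\sigma\det\Delta_{\sigma\otimes\rho}}{\sum_\sigma(\det\Delta_\sigma)^2}.
\end{equation}
The sums are over the $4^g$ spin structures, and $\Delta=\bar\partial^*\bar\partial$. We then show that the right-hand side has a unique rapidly convergent expansion in trace functions of multicurves, and that its coefficients are the limiting probabilities of these multicurves. This gives the limits of the normalized polynomials $\widetilde P_{G_n}(2,2)$ and $P_{G_n}(2,2,A,B)$. It also describes the isotopy type of the clusters, the finer information which \cite{Kr} proposed to keep in a skein module.

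Conformal invariance of the four-state model in the {\em plane} was proved recently in \cite{A2, O}. Our proof does not use these theorems. To our knowledge, (\ref{main}) is the first such formula in genus $g\geq 2$ for a critical lattice model that does not reduce to free fermions. Earlier work is discussed in section \ref{prior}.

The proof examines the response of the model to a small change of the connection. The surface is covered, apart from finitely many points, by flat cylinders. On each of them the Yang-Baxter equation forces the response to split into a holomorphic and an antiholomorphic current. The correlations of these currents form a conformal block on $\Sigma$, which leaves $4^g$ unknown constants. They are fixed by the fact that $S(H)$ is a boundary.

Section \ref{statements} contains the definitions and the main theorems. The probabilistic estimates are given in section \ref{crossing}. Sections \ref{transfer} and \ref{currents} analyze a single cylinder. Formula (\ref{main}) is proved in section \ref{blocks}, and the limiting probabilities are extracted from it in section \ref{multicurves}.

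\section{The Potts model and loops on surfaces}\label{statements}

A {\em square-tiled surface} is a closed connected surface made of finitely many unit squares in $\mathbb C$, with right sides glued to left sides and top sides to bottom sides by translations. The coordinate $z=x+iy$ makes it a Riemann surface, and such surfaces are dense in the moduli space. The vertices of the squares are called {\em corners}. Fix a square-tiled surface $\Sigma$ of genus $g\geq2$.

For even $n$, divide each square into $n^2$ {\em tiles}. Color the vertex $(j/n,j'/n)$ black if $j+j'$ is even, and white otherwise. The black diagonals of the tiles form a cellulation $G_n$, and the white diagonals form its dual $G_n^*$. For a spanning subgraph $H\subset G_n$, let $H^*\subset G^*_n$ consist of the edges not crossing $H$. We draw $S(H)$ on the {\em medial grid}, formed by the segments joining the centers of adjacent tiles. Set
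$$\mathbb P_n(H)=2^{|S(H)|}/Z_n,\qquad Z_n=\sum_H2^{|S(H)|}.$$
Let $v$ and $e(H)$ be the numbers of vertices and edges, and let $r(S)$ be the rank of the subgroup of $H_1(\Sigma)$ generated by the loops of $S$. By \cite[sections 4--6]{Kr},
\begin{equation}\label{Euler}
|S(H)|\;=\;2c(H)+e(H)-v-s(H)\;=\;c(H)+k(H)+r(S(H)).
\end{equation}
The random cluster measure $\phi_n$ of the critical four-state Potts model has weights $4^{c(H)}2^{e(H)}$. Thus it differs from $\mathbb P_n$ by the bounded topological factor $2^{s(H)}$.

For an $SU(2)$ connection $\nabla$ on $\Sigma\times\mathbb C^2$, not necessarily flat, define the gauge invariant quantity
$$W_n(\nabla)=\mathbb E_n\prod_{\ell\in S(H)}\tfrac12\tr\hol_\nabla(\ell).$$
Fix a smooth conformal metric on $\Sigma$. Let $L$ be a spin bundle, or its tensor product with a flat unitary line bundle. Denote by $\cD_L(\nabla)$ the zeta-regularized determinant of $\bar\partial^*_\nabla\bar\partial^{}_\nabla$ on $L\otimes\mathbb C^2$, which is zero if there is a kernel. The trivial connection is denoted by $\nabla_0$.

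\begin{theorem}\label{thm1}\sl
For every flat $SU(2)$ connection $\nabla$ on $\Sigma$,
$$\lim_{n\to\infty}W_n(\nabla)\;=\;W(\nabla):=\frac{\sum_\sigma\cD_\sigma(\nabla)}{\sum_\sigma\cD_\sigma(\nabla_0)},$$
where $\sigma$ ranges over the spin structures of $\Sigma$.
\end{theorem}

A {\em multicurve} is an isotopy class of finite, possibly empty, collections of disjoint essential simple loops. Call a function $p$ on multicurves {\em rapidly decreasing} if $\sum_S|p(S)|e^{\beta\,{\rm length}(S)}<\infty$ for every $\beta$, where the length is hyperbolic. The essential loops of $S(H)$ divide $\Sigma$ into two parts. One of them, called black, agrees with a neighborhood of $H$ outside a union of disks. For a multicurve $S$ that bounds modulo $2$, let $V_\pm(S)$ be the images in $H_1(\Sigma)$ of the first homology of its two sides. Let $g_\pm(S)$ be their genera.

\begin{theorem}\label{thm2}\sl
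There is a unique rapidly decreasing function $p$ such that
\begin{equation}\label{expansion}
W(\nabla)=\sum_Sp(S)\prod_{\ell\in S}\tfrac12\tr\hol_\nabla(\ell)
\end{equation}
for all flat $\nabla$. It is a probability distribution that depends only on the complex structure of $\Sigma$. The $\mathbb P_n$-probability that the essential loops form $S$, with a prescribed side black, converges to $p(S)/2$. Consequently
\begin{align*}
\frac{\widetilde P_{G_n}(2,2)}{Z_n}&\longrightarrow\frac14\sum_S\frac{p(S)}{2^{r(S)}}\big([V_+(S)]+[V_-(S)]\big),\\
\frac{P_{G_n}(2,2,A,B)}{Z_n}&\longrightarrow\frac14\sum_S\frac{p(S)}{2^{r(S)}}\big(A^{g_+(S)}B^{g_-(S)}+A^{g_-(S)}B^{g_+(S)}\big).
\end{align*}
Under $\phi_n$, the limiting probability of $S$ with the side $\pm$ black is proportional to $4^{g_\pm(S)}p(S)$.
\end{theorem}

{\bf Remarks.}

{\bf 1.} Some probabilities have a closed form. For holonomy $\chi\oplus\chi^{-1}$, the bosonization formula \cite{AMV} gives
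$$W=\sum_{\mu\in H_1(\Sigma;\mathbb Z)}\chi(\mu)^2\,e^{-\pi\|\mu\|^2}\Big/\sum_{\mu\in H_1(\Sigma;\mathbb Z)}e^{-\pi\|\mu\|^2},$$
where $\|\mu\|$ is the $L^2$ norm of the dual harmonic form. If $\chi^4=1$, the product of the numbers $\re\chi(\ell)$ over $S(H)$ is the indicator that $\chi^2$ is trivial on all loops. So this formula gives the limiting probability that all loops lie in a given index two subgroup of $H_1(\Sigma)$.

{\bf 2.} The argument uses the $SU(2)$ symmetry special to $Q=4$, and the fact that the squares are glued by translations. We make no claim about other values of $Q$, or about convergence of the loops as parametrized curves.

\subsection{Prior results on loops and connections}\label{prior}
Traces of flat $SL_2$ connections were introduced as observables for random loops by R. Kenyon \cite{Ke}, in the double-dimer model. J. Dub\'edat \cite{Du} identified their limits in punctured planar domains with isomonodromic tau functions. M. Basok and D. Chelkak \cite{BC} recovered probabilities from these limits by expanding entire functions on a representation variety, and section \ref{multicurves} follows their idea. On closed surfaces there are results for models with a determinantal structure, notably spanning forests \cite{KK} and dimers \cite{BLR, Ba}.

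In the plane, convergence of the associated six-vertex height function to the Gaussian free field was proved in \cite{DKLM, A1}, and convergence of the four-state loops in \cite{A2, O}. The relation between the Heisenberg chain and level one current algebra was predicted by I. Affleck \cite{Af}. The use of conformal blocks in section \ref{blocks} is modeled on holomorphic factorization in the Wess-Zumino-Witten model \cite{Wi}. Section \ref{transfer} builds on the analysis of eigenvalues through fusion relations \cite{KP} and on the chiral monodromy matrices of \cite{BLZ}. The analytic bounds needed there are proved below.

\section{Crossing estimates}\label{crossing}

We use the FKG inequality and the comparison of boundary conditions \cite{Gr}, together with the following theorem of \cite{DST}. In the critical random cluster model with $Q=4$ on the square lattice, a rectangle of a given aspect ratio is crossed the long way with probability bounded below, uniformly in its size and in the boundary conditions imposed at a distance equal to its width. Joining finitely many rectangles gives:

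\smallskip
$(*)$ {\sl An annulus of a fixed shape contains a circuit of $H$ separating its boundary components with $\phi_n$-probability at least $c>0$, given any configuration outside the annulus. The same holds for $H^*$.}
\smallskip

This applies to round annuli on all scales above the mesh, including those centered at a corner, and to flat cylinders of a fixed modulus. By (\ref{Euler}), upper bounds pass between $\phi_n$ and $\mathbb P_n$ at the cost of a factor $4^g$. Constants $c,C>0$ never depend on $n$.

\begin{lemma}\label{tails}\sl
Let $N_\delta$ be the largest number of edge-disjoint arcs of diameter at least $\delta$ in $S(H)$.

(1) A given ball of radius $\epsilon$ meets a loop of diameter at least $\delta$ with probability at most $C_\delta(\epsilon+1/n)^c$.

(2) $\sup_n\mathbb E_n\,e^{\beta N_\delta}<\infty$ for all $\beta,\delta>0$.

(3) The expected number of loops in a given flat disk that surround a given point and have diameter at least $\epsilon$ is $O(1+|\log\epsilon|)$.
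\end{lemma}

{\em Proof.} A loop cannot cross a circuit of $H^*$, so (1) follows by applying $(*)$ to concentric annuli.

Consider an annulus of radii $u,2u$. The number $\nu$ of arcs crossing it is at most twice the number of crossing components of the part of $H$ in the annulus. Reveal these components one at a time. After each step the remaining configuration is dominated by the wired measure on the annulus, so by $(*)$ there is a further crossing with probability at most $1-c$. Hence $\phi_n(e^{c'\nu})\leq2$ for some $c'>0$, given any configuration outside. This implies (3), since on each dyadic scale the loops in question cross one of boundedly many annuli.

For (2), take such annuli centered at the $O(u^{-2})$ points of a $u$-net, with $u\ll\delta$, omitting those near corners. An arc of diameter $\delta$ crosses at least $c\delta/u$ of them. They split into boundedly many families of disjoint annuli. H\"older's inequality gives $\phi_n(e^{c\delta N_\delta/u})\leq 2^{C/u^2}$, and $u$ is arbitrary. \qed

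For small $\delta$, the length of the multicurve formed by the essential loops is at most $CN_\delta$. Therefore its laws are tight, and all subsequential limits are rapidly decreasing.

\begin{lemma}\label{reglue}\sl
Consider a closed tiled surface, possibly disconnected, of bounded genus. Cut it along boundedly many horizontal lattice circles, which are the cores of disjoint flat cylinders of a fixed modulus, and reglue it by color-preserving isometries. Then $\sum_H2^{|S(H)|}$ changes by a bounded factor.
\end{lemma}

{\em Proof.} By (\ref{Euler}) we may use the random cluster weights. For one of the cylinders, let $\mathcal A$ be the event that $H$ has no edge in the two rows adjacent to the core. Let $q$ be its probability under the free measure on the cylinder. Given any configuration outside, the probability of $\mathcal A$ is at most $q$, since $\mathcal A$ is decreasing. It is also at least $cq$. Indeed, with probability at least $c$ there are circuits of $H^*$ on both sides of the core, and between the outermost ones the measure is the free measure of a smaller graph.

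So the partition function is comparable to the total weight of the subgraphs satisfying all the events $\mathcal A$, divided by the product of the numbers $q$. Neither quantity is affected by regluing. \qed

\subsection{Variations of the connection}
Let $F$ be a function of connections, and let $\alpha_1,\dots,\alpha_r$ be $\su$-valued $1$-forms {\em with pairwise disjoint supports}. Write
$$F(\nabla;\alpha_1,\dots,\alpha_r)=\partial_{t_1}\cdots\partial_{t_r}F\big(\nabla+\textstyle\sum t_j\alpha_j\big)\big|_{t=0}.$$
Suppose $\nabla$ is flat. Using partitions of unity, one may assume that the $\alpha_j$ are supported inside disjoint closed disks $D_j$. One may also assume that $\alpha_j=a_jX_j$ in a flat trivialization over $D_j$, where $a_j$ is a real $1$-form and $X_j\in\su$.

Besides smooth $a_j$ we allow the {\em elementary} forms
$$f(x)\,1_{[y_1,y_2]}(y)\,dx,\qquad f(x)\,\delta(y-y_0)\,dy$$
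in a flat disk, with $f$ smooth and the heights rounded to multiples of $2/n$. In all cases $da_j$ is a finite measure.

\begin{lemma}\label{variation}\sl
There are functions $\Gamma_n$ on $D_1\times\dots\times D_r$, independent of the $a_j$, such that
\begin{equation}\label{Gamma}
W_n(\nabla;\alpha_1,\dots,\alpha_r)=\int\Gamma_n(u_1,\dots,u_r)\,da_1(u_1)\cdots da_r(u_r).
\end{equation}
On compact subsets of the interior, $|\Gamma_n|\leq C$ and $|\Gamma_n(u)-\Gamma_n(u')|\leq C(|u-u'|+1/n)^c$.

For elementary forms, the part of $W_n(\nabla+\sum t_j\alpha_j)$ that is odd in every $t_j$, divided by $t_1\cdots t_r$, converges to (\ref{Gamma}) as $t\to0$, uniformly in $n$.
\end{lemma}

{\em Proof.} Fix $H$. The derivative is a sum over choices of a strand $\ell_j$ of $S(H)\cap D_j$ for each $j$. The summand is $\prod_j\int_{\ell_j}a_j$ times a bounded product of normalized traces, with $X_j$ inserted on $\ell_j$. Closed loops in $D_j$ contribute nothing, since $\tr X_j=0$. For an arc $\ell$, let $b_\ell$ be the indicator of its left side in $D_j$, minus the value of this indicator at a fixed interior point. By Stokes' theorem $\int_\ell a_j=\int b_\ell\,da_j$. Taking expectations defines $\Gamma_n$.

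On a compact set only arcs of diameter at least some $\delta$ contribute, so $|\Gamma_n|\leq C\,\mathbb E_nN_\delta^r$. The random sums at $u$ and $u'$ agree unless such an arc passes between some $u_j$ and $u_j'$. Lemma \ref{tails} and the Cauchy-Schwarz inequality give both bounds.

For the last assertion, split the product defining $W_n$ into two factors. The loops contained in the disks give $\prod_j\prod_{\ell\subset D_j}\cos(t_j\|X_j\|\int_\ell a_j)$. This factor is even in each $t_j$. It differs from $1$ by at most $\min(2,C|t|^2\Xi)$, where $\Xi=\sum_j\sum_{\ell\subset D_j}(\int_\ell a_j)^2$. By Stokes' theorem and lemma \ref{tails}(3),
$$\mathbb E_n\Xi\leq C\sum_j\iint\big(1+\big|\log|u-u'|\big|\big)\,|da_j(u)|\,|da_j(u')|\leq C.$$
The derivatives of order $m$ of the other factor are $O(N_\delta^m)$. The assertion now follows from lemma \ref{tails}(2). \qed

\section{The transfer matrix of a cylinder}\label{transfer}

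Orient each medial segment with the black vertex on its left, and let it carry an index in $\{1,2\}$. The loops follow these orientations. Hence $Z_nW_n(\nabla)$ is the contraction of the parallel transport matrices on the segments with the tensors $\delta_{lt}\delta_{br}+\delta_{lb}\delta_{rt}$ at the centers of the tiles. Here $l,r,b,t$ are the left, right, bottom and top indices. On the segments pointing left or down, change the basis by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. All transports then go right or up. Every tensor becomes the operator $2P-1$ from $(l,b)$ to $(r,t)$, where $P$ exchanges the factors of $\mathbb C^2\otimes\mathbb C^2$.

Consider a horizontal cylinder with $N$ tiles in each row, $N$ even. Rescale it to circumference $1$ and give it a connection $d+a(x)dx$. One row acts on $V_N=(\mathbb C^2)^{\otimes N}$ by $2^NT_a(0)$, where
$$T_a(\lambda)=\tr_0\big(g_NR_{0N}(\lambda)\cdots g_1R_{01}(\lambda)\big),\qquad R(\lambda)=P-\tfrac12-i\lambda.$$
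The index $0$ refers to an auxiliary copy of $\mathbb C^2$, on which the horizontal transports $g_j$ act. This is the transfer matrix of the Heisenberg chain. A gauge transformation reduces it to the usual form with a single twist.

We recall its algebraic properties, see \cite{KRS, KR}. The operators $T_a(\lambda)$ commute for fixed $a$, and $T_a(\lambda)^*=T_a(\bar\lambda)$. The operator $T_0(i/2)$ is the cyclic shift. The entries $M_{jk}(\lambda)$ of $R_{0N}\cdots R_{01}$, viewed as a $2\times2$ matrix, satisfy the Yang-Baxter relations
\begin{equation}\label{YB}
(\lambda-\lambda')[M_{jk}(\lambda),M_{lm}(\lambda')]=\pm i\big(M_{lk}(\lambda)M_{jm}(\lambda')-M_{lk}(\lambda')M_{jm}(\lambda)\big),
\end{equation}
where the sign will not matter. Finally, there is the fusion relation
\begin{equation}\label{fusion}
T_a(\lambda+\tfrac i2)\,T_a(\lambda-\tfrac i2)=(\lambda^2+1)^N+(i\lambda)^N\,T^{(1)}_a(\lambda).
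\end{equation}
Here $T_a^{(1)}$ is defined with an auxiliary space of spin $1$ and with $R^{(1)}(\lambda)=\mathbf S\cdot\boldsymbol\sigma-i\lambda$, where $\mathbf S$ are the spin matrices and $\boldsymbol\sigma$ the Pauli matrices. The eigenvalues of $\mathbf S\cdot\boldsymbol\sigma$ are $1$ and $-2$.

Normalize $T_a$ by the function
$$\kappa(\lambda)=2\,\frac{\Gamma(\frac54+\frac{i\lambda}2)\,\Gamma(\frac54-\frac{i\lambda}2)}{\Gamma(\frac34+\frac{i\lambda}2)\,\Gamma(\frac34-\frac{i\lambda}2)},\qquad \kappa(\lambda+\tfrac i2)\,\kappa(\lambda-\tfrac i2)=\lambda^2+1.$$
It has no zeros or poles for $|\im\lambda|\leq1$, it grows linearly there, and $\kappa(i/2)=1$. Put $\zeta=e^{\pi\lambda}$ and $\tau_a(\zeta)=T_a(\lambda)/\kappa(\lambda)^N$. Define the self-adjoint operator
\begin{equation}\label{Ham}
\sH_{N,a}=-\frac N{2\pi}\,\tau_a(i)^{-1}\tau_a'(i)=\frac N{2\pi^2}\sum_j\big(g_jP_{j,j+1}g_j^{-1}-1+2\log2\big),
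\end{equation}
where $g_j$ now acts on the factor $j+1$. Its eigenvalues are called {\em energies}. We omit the subscript $a$ when $a=0$.

\begin{lemma}\label{eigen}\sl
Let $\Lambda(\zeta)$ be a joint eigenvalue of the operators $\tau_a(\zeta)$, and let $E$ be its energy. Uniformly in $a$ and in large $N$,
$$E\geq-C,\qquad N\log|\Lambda(1)|\leq C-cE.$$
If $E$ remains bounded as $N\to\infty$, there are bounded real numbers $h_\pm$ such that, for small fixed $\epsilon>0$,
\begin{gather*}
E=h_++h_-+o(1),\qquad N\log|\Lambda(1)|=-2\pi E+o(1),\\
\Lambda(i)=\pm e^{2\pi i(h_--h_++o(1))/N},\qquad \log|\Lambda((\epsilon N)^{\pm1})|=-2\pi\epsilon h_\pm+O(\epsilon^3)+o(1).
\end{gather*}
\end{lemma}

{\em Proof.} For $\lambda=\xi+i/2$ with $\xi$ real, the matrices $R/|\xi+i|$ and $R^{(1)}/|\xi+3i/2|$ are unitary, and $|\kappa|=|\xi+i|$. Transposition in a factor of $V_N$, followed by conjugation by $\sigma^y$, takes $R(\lambda)$ to $-R(-\lambda)$, and similarly for $R^{(1)}$. So the resulting norm bounds on the entries of the products also hold for $\im\lambda=-1/2$. By the maximum principle,
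\begin{equation}\label{contraction}
\|M_{jk}(\lambda)\|\leq|\kappa(\lambda)|^N\qquad{\rm for}\ |\im\lambda|\leq1/2,
\end{equation}
and $|\Lambda|\leq2$ in the half-plane $\re\zeta\geq0$.

Write $\Lambda(i\zeta)\Lambda(-i\zeta)=1+\Upsilon(\zeta)$. By (\ref{fusion}) and the same argument, $|\Upsilon|\leq3$ in this half-plane. Also $\Upsilon$ vanishes to order $N$ at $1$, so the Schwarz lemma gives
\begin{equation}\label{Schwarz}
|\Upsilon(\zeta)|\leq3\left|\frac{\zeta-1}{\zeta+1}\right|^N.
\end{equation}
Let $\zeta_j$ be the finitely many zeros of $\Lambda$ in the open half-plane. They are symmetric under conjugation. If $\im\zeta_j\geq0$ then $\Upsilon(-i\zeta_j)=-1$, and so
\begin{equation}\label{zeros}
|\im\zeta_j|\leq C(1+|\zeta_j|^2)/N.
\end{equation}
For $t>0$ one has $|\Lambda(\pm it)|^2=1+\Upsilon(t)$. At $0$ and $\infty$ the function $\Lambda$ decays at most like a power of $|\log\zeta|$. Its canonical factorization therefore has no singular factor:
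\begin{equation}\label{factor}
\Lambda(\zeta)=\pm\prod_j\frac{\zeta-\zeta_j}{\zeta+\zeta_j}\;\exp\left(\frac1\pi\int_0^\infty\frac{\zeta\,f(t)}{\zeta^2+t^2}\,dt\right),\qquad f=\log(1+\Upsilon).
\end{equation}
Since $f$ vanishes to order $N$ at $1$, we may differentiate at $\zeta=i$:
$$\frac{2\pi E}N=\sum_j\frac{2\zeta_j}{1+\zeta_j^2}-\frac1\pi\int_0^\infty\frac{t^2+1}{(t^2-1)^2}\,f(t)\,dt.$$
By (\ref{Schwarz}), the positive part of $f$ and the interval $[1/2,2]$ contribute $O(1/N)$ to this integral and to the one for $\log|\Lambda(1)|$. By (\ref{zeros}), the zeros stay away from $\pm i$. Thus the non-negative quantity
$$\mathcal E=\sum_j\frac{\re\zeta_j}{1+|\zeta_j|^2}+\int_0^\infty\frac{\max(-f,0)}{1+t^2}\,dt$$
satisfies $cN\mathcal E-C\leq E\leq CN\mathcal E+C$ and $N\log|\Lambda(1)|\leq C-cN\mathcal E$. This proves the first two inequalities.

Now let $E$ be bounded, so $\mathcal E=O(1/N)$. Together with (\ref{zeros}), this shows that each zero satisfies $|\zeta_j|\geq cN$ or $|\zeta_j|^{-1}\geq cN$. Define
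$$\frac{2\pi h_+}N=\sum_{|\zeta_j|>1}\frac2{\zeta_j}-\frac1\pi\int_1^\infty\frac{f(t)}{t^2}\,dt,\qquad
\frac{2\pi h_-}N=\sum_{|\zeta_j|<1}2\zeta_j-\frac1\pi\int_0^1f(t)\,dt.$$
These numbers are bounded. Expand the logarithms of the factors of (\ref{factor}) with $|\zeta_j|>1$ in odd powers of $\zeta$. The higher terms are controlled by conjugation symmetry and the inequality $|\re\zeta_j^{-m}|\leq m|\zeta_j|^{1-m}\re\zeta_j^{-1}$ for odd $m$. For the integral, (\ref{Schwarz}) and the bound on $\mathcal E$ give $\int_1^\infty t^{-4}|f|\,dt=O(N^{-3})$. The remaining factors are treated in the same way in the variable $1/\zeta$. The result is
$$\log(\pm\Lambda(\zeta))=-\frac{2\pi}N\big(h_+\zeta+h_-\zeta^{-1}\big)+O\big(N^{-3}(|\zeta|+|\zeta|^{-1})^3\big)$$
for real $\zeta$ between $(\epsilon N)^{-1}$ and $\epsilon N$. The same expansion holds for the value and the derivative at $\zeta=i$, because the interval $[1/2,2]$ makes an exponentially small contribution there. \qed

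\begin{lemma}\label{trace}\sl
$\|\tau(1)\|\geq1$, and $\Tr\tau(1)^M\leq C$ for even $M$ with $M/N$ in a fixed compact subset of $(0,\infty)$. Hence the lowest energy of $\sH_N$ is bounded, and so is the number of energies below any given level.
\end{lemma}

{\em Proof.} The loop partition function of the $N\times M$ torus is $(2\kappa(0))^{NM}\Tr\tau(1)^M$. Lemma \ref{reglue} gives
$$(\Tr\tau(1)^M)^2\leq C\Tr\tau(1)^{2M}\leq C\|\tau(1)\|^M\Tr\tau(1)^M,$$
and $\|\tau(1)\|^M\leq C$ by lemma \ref{eigen}. This proves the upper bound.

Orienting the loops gives the six-vertex model with weights $1,1,2$. By Lieb's formula \cite{Li}, proved in \cite{DKKMT}, its partition function per vertex tends to $4\Gamma(\frac54)^2/\Gamma(\frac34)^2=2\kappa(0)$. Denoting by $\mu_N$ the norm of $\tau(1)$ for circumference $N$, this says that $\mu_N^{1/N}\to1$. Exchanging the two directions of the torus gives $\Tr\tau(1)^M\geq\mu_M^N$. Take $M$th roots and let $M\to\infty$ to get $\mu_N\geq1$. The last assertion follows from lemma \ref{eigen}. \qed

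For $X\in\mathfrak{sl}_2(\mathbb C)$, let $X^{(j)}$ denote its action on the $j$th factor of $V_N$, and set
$$I_m(X)=\sum_je^{-2\pi imj/N}X^{(j)}.$$
The next lemma is the source of conformal invariance.

\begin{lemma}\label{selection}\sl
Fix $m\neq0$. Let $\psi,\psi'$ be joint unit eigenvectors of $\tau$, whose energies $E,E'$ converge to finite limits. Then $\langle\psi',I_m(X)\psi\rangle$ is bounded, and it tends to zero unless $E'-E\to\pm m$.
\end{lemma}

{\em Proof.} Passing to a subsequence, assume that $h^{}_\pm,h'_\pm$ converge and that the matrix element is non-zero. Then the eigenvalues of the shift on $\psi,\psi'$ have ratio $e^{\pm2\pi im/N}$. By lemma \ref{eigen}, the limits of $h^{}_+-h^{}_-$ and $h'_+-h'_-$ differ by $\pm m$.

Put $D(\zeta)=\tr_0(X^{(0)}M(\lambda))/\kappa(\lambda)^N$. Since $X^{(0)}+X^{(1)}$ commutes with $R_{01}$, the commutator $[X^{(1)},\tau(\zeta)]$ is, up to sign, the difference between $D(\zeta)$ and its translate by one site. Taking matrix elements gives
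\begin{equation}\label{Ward}
|\Lambda'(\zeta)-\Lambda(\zeta)|\;|\langle\psi',I_m(X)\psi\rangle|\leq2\pi|m|\;|\langle\psi',D(\zeta)\psi\rangle|,
\end{equation}
where $\Lambda'$ is the eigenvalue on $\psi'$. The right side is bounded by (\ref{contraction}). Let $\zeta_\pm=(\epsilon N)^{\pm1}$ with $\epsilon$ small. If the limits of $h^{}_\pm$ and $h'_\pm$ differ, then $|\Lambda'(\zeta_\pm)-\Lambda(\zeta_\pm)|\geq c$ by lemma \ref{eigen}. This happens for at least one sign, which proves boundedness.

The values of $\lambda$ corresponding to $\zeta_\pm$ are at distance $\frac2\pi\log(\epsilon N)$. So (\ref{YB}) and (\ref{contraction}) give $\|[D(\zeta_+),\tau(\zeta_-)]\|\to0$. If the limits differ for both signs, it follows that $\langle\psi',D(\zeta_+)\psi\rangle\to0$, and by (\ref{Ward}) the matrix element tends to zero. If they differ for only one sign, then $E'-E\to\pm m$. \qed

\section{Currents and connections on a cylinder}\label{currents}

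Order a joint orthonormal eigenbasis of $\tau$ by energy, and use it to identify $V_N$ with the span of the first $2^N$ coordinate vectors of $\ell^2$. Pass to a subsequence along which each energy converges, possibly to $+\infty$. Let $\mathcal V$ be the algebraic span of the coordinate vectors with finite limiting energy, and let $\sH$ be the limiting diagonal operator on $\mathcal V$. By lemma \ref{trace}, $\mathcal V\neq0$ and $\sH$ has finitely many eigenvalues below any level.

Recall that the affine algebra $\widehat{\mathfrak{sl}}_2$ at level $k$ has the relations
$$[J_m(X),J_l(Y)]=J_{m+l}([X,Y])+k\,m\,\delta_{m,-l}\tr(XY).$$

\begin{lemma}\label{affine}\sl
Along a subsequence, $I_m(X)\psi\to(J_m(X)+\bar J_{-m}(X))\psi$ in norm for all $\psi\in\mathcal V$. Here $J,\bar J$ are commuting unitary representations of $\widehat{\mathfrak{sl}}_2$ on $\mathcal V$ at level one, and $J_m,\bar J_m$ lower the energy by $m$. In particular $\mathcal V$ is infinite dimensional, so it is dense in $\ell^2$.
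\end{lemma}

{\em Proof.} Let $X=\sigma^z$ and $b_j=\sigma^+_j\sigma^-_{j+1}+\sigma^-_j\sigma^+_{j+1}$. By (\ref{Ham}),
$$[I_{-m},[\sH_N,I_m]]=-\frac{2N}{\pi^2}\,|1-e^{2\pi im/N}|^2\sum_jb_j.$$
Since $\|b_j+b_{j+1}\|=\sqrt2$, every basis vector $\psi$ satisfies
\begin{equation}\label{sumrule}
\sum_{\psi'}(E'-E)\big(|\langle\psi',I_m\psi\rangle|^2+|\langle\psi',I_{-m}\psi\rangle|^2\big)\leq4\sqrt2\,m^2.
\end{equation}
The other Pauli matrices satisfy the same bound. For $\psi\in\mathcal V$ and $m\neq 0$, the terms with $E'\leq E+1$ are bounded by lemmas \ref{trace} and \ref{selection}. So the part of $I_m\psi$ with energy above $K$ has norm $O(K^{-1/2})$. Along a subsequence $I_m\psi$ converges in norm, and by lemma \ref{selection} the limit has two components, of energies $E\mp m$. These define $J_m\psi$ and $\bar J_{-m}\psi$. The operators $I_0$ commute with $\sH_N$ and give representations of $\mathfrak{sl}_2$ of bounded dimension, so they also converge along a subsequence.

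The relations $[I_m(X),I_l(Y)]=I_{m+l}([X,Y])$ and $I_m(X)^*=I_{-m}(X^*)$ pass to the limit. Separate the terms according to their effect on the energy. For non-zero $m,l$ this gives
$$[J_m(X),J_l(Y)]=J_{m+l}([X,Y])\ \ {\rm if}\ m+l\neq0,\qquad [J_m(X),\bar J_{-l}(Y)]=0\ \ {\rm if}\ m\neq l.$$
The first relation also holds for $\bar J$. Each mode is a sum of commutators of modes with large indices, so the second relation holds for $m=l$ too.

The Lie algebra presented by the first relation is perfect, and it maps onto $\mathfrak{sl}_2[t,t^{-1}]$. The kernel consists of combinations of the elements $[J_m(X),J_{-m}(Y)]$. By the Jacobi identity an element of the kernel commutes with all modes of large index, and hence it is central. The universal central extension of the loop algebra is $\widehat{\mathfrak{sl}}_2$ \cite{Ga}. So $J,\bar J$ extend to commuting representations of $\widehat{\mathfrak{sl}}_2$. They are unitary and have positive energy. Thus $\mathcal V$ is an orthogonal sum of tensor products of integrable highest weight modules, with non-negative integer levels $k,\bar k$ \cite{Ka}. The relation for $[I_m,I_{-m}]$ gives $k=\bar k$ and $I_0\to J_0+\bar J_0$.

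It remains to find $k$. For $X=\sigma^z$, the limiting operators satisfy $[I_{-1},[\sH,I_1]]=4k$. In the lattice expectation of this double commutator, the contribution of the high energies is non-negative up to $o(1)$. Hence $4k\leq4\sqrt2$, and $k\leq1$.

Suppose that $k=0$ occurs. Then there is a unit vector $\psi\in\mathcal V$ with $\Theta\psi\to0$, where $\Theta=\sum_j\sin(2\pi j/N)\,\sigma^z_j$. The projection onto $\psi$ is at most $C\tau(1)^N$. In the $\sigma^z$ basis, the diagonal of $\tau(1)^N/\Tr\tau(1)^N$ is the law of the arrows crossing a horizontal circle of the $N\times N$ torus, when the loops are oriented independently at random. By lemma \ref{trace}, under this law $|\Theta|=o(1)$ with probability bounded below.

On the other hand, fix an integer $q$. By $(*)$ there is $\epsilon>0$ such that with probability at least $1-1/q$ there are $q$ loops which surround the $\epsilon$-ball about the point $x=0$ of the circle and lie in the ball of radius $1/8$. Since the sine is increasing there, each contributes at least $\epsilon$ in absolute value to $\Theta$, with an independent sign. The Littlewood-Offord inequality \cite{Er} bounds the probability of $|\Theta|<\epsilon$ by $O(q^{-1/2})$. This is a contradiction for large $q$. \qed

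For a smooth $\su$-valued function $\xi=\sum\xi_me^{-2\pi imx}$, put $J(\xi)=\sum J_m(\xi_m)$ and $\bar J(\xi)=\sum\bar J_{-m}(\xi_m)$. We use the following facts about unitary modules of positive energy \cite{GW, PS}. The modes are bounded relative to $(\sH+C)^{1/2}$, with bounds polynomial in $m$. The operators $J(\xi)+\bar J(\xi)$ are essentially skew-adjoint on $\mathcal V$, and they generate a unitary representation $U$ of the loop group of $SU(2)$. If
\begin{equation}\label{Ha}
\sH(a)=\sH+\frac{J(a)-\bar J(a)}{2\pi i}-\frac1{4\pi^2}\int_0^1\tr a^2\,dx,
\end{equation}
then $U(\gamma)\,\sH\,U(\gamma)^{-1}=\sH(-\gamma'\gamma^{-1})$ for every smooth loop $\gamma$.

\begin{lemma}\label{semigroup}\sl
The operators $U_N(\gamma)=\bigotimes_j\gamma(j/N)$ converge strongly to $U(\gamma)$. Let $a=\sum t_lf_l(x)X_l$, where the $f_l$ are smooth and have disjoint supports. If $M$ is even and $M/N\to s>0$, then $\tau_a(1)^M\to e^{-2\pi s\sH(a)}$ in norm. For $a=0$ the convergence holds in the Hilbert-Schmidt norm.
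\end{lemma}

{\em Proof.} For $\psi\in\mathcal V$ one has $\|I_m\psi\|\leq C_\psi(1+|m|)$. This is trivial for $|m|\geq N/4$. For the other $m$ it follows from (\ref{sumrule}), since by lemma \ref{eigen} the terms with $E'\leq E+1$ vanish unless $m$ is bounded. Hence the generators of $U_N(e^{t\xi})$ converge on the core $\mathcal V$, and the unitary groups converge strongly. Exponentials generate the loop group, so the first assertion follows.

Let $t=(t_l)$ range over a large bounded set. Expanding (\ref{Ham}) gives
$$\sH_{N,a}=\sH_N+j_N+q_N+O(1/N),$$
where $j_N$ is linear in $t$, and $q_N$ is quadratic and uniformly bounded. For every real $u$, Taylor's formula also gives $\|\sH_{N,ua}-\sH_N-uj_N\|\leq Cu^2$. Since $\sH_{N,ua}\geq-C$, we get
$$\pm j_N\leq u^{-1}(\sH_N+C)+Cu\qquad{\rm for\ all}\ u>0.$$
Put $F_N=(\sH_N+b)^{-1/2}$, which converges in norm to the compact operator $F=(\sH+b)^{-1/2}$. For large $b$, the operators $B_N=F_Nj_NF_N$ and $F_Nq_NF_N$ have norm at most $1/4$. The compression of $B_N$ to the energies above $K$ has norm $O(K^{-1/2})$. Pass to a subsequence along which the coefficients of $B_N$, $B_N^2$, $q_N$, as polynomials in $t$, converge weakly. Call the limits $B$, $B^{(2)}$, $q$.

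Let $\Pi$ be the projection onto the limiting energies at most $K$. By the Schur complement formula, the compression of $(1+B_N+F_Nq_NF_N)^{-1}$ to the range of $\Pi$ is the inverse of
$$\Pi\big(1+B_N+F_Nq_NF_N-B_N(1-\Pi)B_N\big)\Pi+O(K^{-1/2}).$$
Let $N\to\infty$ and then $K\to\infty$. Since $F$ is compact,
$$(\sH_{N,a}+b)^{-1}\longrightarrow F\big(1+B+FqF-B^{(2)}+B^2\big)^{-1}F$$
in norm. Thus $\sH_{N,a}$ has a norm resolvent limit, whose quadratic form is a polynomial of degree at most two in $t$.

If $t_l\|X_l\|\int f_l\,dx\in2\pi\mathbb Z$ for all $l$, then $a=-\gamma'\gamma^{-1}$ for a loop $\gamma$, and $\sH_{N,a}=U_N(\gamma)\sH_NU_N(\gamma)^{-1}$. For these $t$ the limit is $\sH(a)$. They include a grid with three values in each coordinate, which determines a quadratic polynomial. So the limit is $\sH(a)$ for all $t$, and no further subsequence was needed.

Finally, $\|\tau_a(1)^M-e^{-2\pi s\sH_{N,a}}\|\to0$ by lemma \ref{eigen}. For $a=0$ the traces are bounded by lemma \ref{trace}, so norm convergence implies Hilbert-Schmidt convergence. \qed

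\section{Conformal blocks and determinants}\label{blocks}

We need two results of D. Quillen \cite{Qu}. First, $\cD_L(\nabla_0+\alpha)=e^{-\|\alpha\|^2}|\Psi_L(\alpha^{0,1})|^2$, where $\Psi_L$ is holomorphic and $\|\cdot\|$ is a multiple of the $L^2$ norm. Second, where $\bar\partial_\nabla$ is invertible, the first variation of $\log\cD_L$ is given by the value of the Green kernel on the diagonal, after subtracting a parametrix that depends locally on $\nabla$. In this section $\cD$ denotes a finite linear combination of functions $\cD_L$ with $H^0(\Sigma,L)=0$.

\subsection{Reduction to the trivial connection}

\begin{lemma}\label{twist}\sl
Let $F_n=W_n-\cD$, or let $F_n=\cD$. Suppose that along a subsequence $F_n(\nabla_0;\alpha_1,\dots,\alpha_r)\to0$ for all $r\geq0$ and all smooth $\alpha_j$ with disjoint supports. Then $F_n(\nabla)\to0$ for every flat $\nabla$ along this subsequence.
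\end{lemma}

{\em Proof.} Call a flat connection {\em good} if it satisfies the hypothesis imposed on $\nabla_0$. This property is gauge invariant. Take an embedded annulus and a $\nabla$-parallel $\su$-valued section $X$ over it. Let $\omega$ be the differential of a function that equals $0$ near one boundary component and $1$ near the other. The flat connections $\nabla+t\omega X$ are called {\em twists} of $\nabla$.

We claim that a twist of a good connection is good. It suffices to test it on forms supported in disjoint disks. Isotopic annuli give gauge equivalent twists, so we may assume that the annulus misses the disks. The functions
$$f_n(t)=F_n(\nabla+t\omega X;\alpha_1,\dots,\alpha_r)$$
are entire. They are locally uniformly bounded by lemma \ref{tails}(2), because each crossing of the annulus costs a factor of at most $e^{C|t|}$. Choose forms $\omega_1,\dots,\omega_m$ like $\omega$ in disjoint parallel subannuli. A gauge transformation supported in the annulus takes $\nabla+\sum t_l\omega_lX$ to $\nabla+(\sum t_l)\omega X$. Therefore
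$$f_n^{(m)}(0)=F_n(\nabla;\alpha_1,\dots,\alpha_r,\omega_1X,\dots,\omega_mX)\longrightarrow0.$$
Vitali's theorem proves the claim.

Twisting $\nabla_0$ along two disjoint, homologically independent curves produces an irreducible flat connection. Twists act transitively on the gauge classes of such connections. Indeed, they include the Hamiltonian flows of the trace functions of simple curves, and the differentials of these functions span the cotangent spaces of this connected symplectic manifold \cite{GX}. So all irreducible flat connections are good. They are dense, and the $W_n$ are equicontinuous functions of the holonomy by tightness. \qed

\subsection{Correlations of currents}
Consider systems of differential forms
$$\big\langle\bJ^{X_1}(z_1)\cdots\bJ^{X_q}(z_q)\,\bar\bJ^{X_{q+1}}(z_{q+1})\cdots\bar\bJ^{X_r}(z_r)\big\rangle,\qquad r\geq0,$$
multilinear in the $X_j\in\mathfrak{sl}_2(\mathbb C)$ and independent of the order of the factors. We require the following properties.

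(1) At distinct points they are holomorphic $1$-forms in $z_1,\dots,z_q$ and antiholomorphic $1$-forms in the other variables. There is no singularity when a $\bJ$ meets a $\bar\bJ$.

(2) Inside the brackets, as $z\to w$,
$$\bJ^X(z)\,\bJ^Y(w)=\frac{\tr(XY)\,dz\,dw}{(z-w)^2}+\frac{dz}{z-w}\,\bJ^{[X,Y]}(w)+{\rm regular\ terms}.$$

(3) $\bJ^X(z)\,\bJ^X(w)\to0$ as $z\to w$ if $X$ is nilpotent.

\noindent
The analogues of (2) and (3), in $\bar z,\bar w$, are required for $\bar\bJ$. Such a system {\em represents} a function $F$ of connections if
\begin{equation}\label{represent}
F(\nabla_0;a_1X_1,\dots,a_rX_r)=\Big\langle\prod_j\frac1{2\pi i}\int_\Sigma\big(\bJ^{X_j}-\bar\bJ^{X_j}\big)\wedge a_j\Big\rangle.
\end{equation}

Let $z_0$ be the center of one of the squares. We recall the standard passage from a system to a conformal block at $z_0$. By (1) and (2), iterated contour integrals around $z_0$ define a bilinear form on two copies of the vacuum module of $\widehat{\mathfrak{sl}}_2$ at level one. This form determines the system near $z_0$. By (3) it factors through the irreducible quotient $\mathcal L$ of the vacuum module.

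Suppose that the system extends to all of $\Sigma$ in each variable when the other variables are near $z_0$. The residue theorem then shows that the form is invariant under $\mathfrak{sl}_2\otimes\mathcal O(\Sigma\smallsetminus z_0)$ in the first factor, and under the conjugate algebra in the second. Here $\mathcal O$ denotes meromorphic functions with poles only at $z_0$. The invariant functionals on $\mathcal L$ form a space $\mathcal B$ of dimension $2^g$, by the Verlinde formula \cite{TUY, Be}. So the system defines an element of the $4^g$-dimensional space $\mathcal B\otimes\overline{\mathcal B}$.

\begin{lemma}\label{fermions}\sl
Each $\cD$ is represented by a system on $\Sigma$, and all elements of $\mathcal B\otimes\overline{\mathcal B}$ arise in this way. Suppose that the restriction of $\cD$ to flat connections is unchanged when the holonomy is multiplied by any character $\pi_1(\Sigma)\to\{\pm1\}$. Then this restriction is a multiple of $W$.
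\end{lemma}

{\em Proof.} Let $K_L(z,w)\sim\sqrt{dz\,dw}/(z-w)$ be the Szeg\H{o} kernel of $L$. The first variation of $\cD_L$ at $\nabla_0$ vanishes by $SU(2)$ invariance. Differentiate Quillen's variation formula in directions with disjoint supports. Only the Green kernel is affected. This gives (\ref{represent}), with brackets equal to $\cD_L(\nabla_0)$ times a holomorphic and an antiholomorphic factor. The holomorphic factor is the sum, over permutations of $\{1,\dots,q\}$ without fixed points, of the product over cycles $(j_1\dots j_m)$ of
$$-\tr(X_{j_1}\cdots X_{j_m})\,K_L(z_{j_1},z_{j_2})\cdots K_L(z_{j_m},z_{j_1}).$$
The antiholomorphic factor is given by the conjugate formula for $X_j\in\su$. These are the Wick sums for the currents $\bJ^X=\psi^*X\psi$ of two free fermions. Properties (1) and (2) follow from the pole of $K_L$. Property (3) follows from antisymmetry, since a nilpotent $X$ has rank one.

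Identify flat line bundles with points $u$ of the Jacobian, and $L$ with a point $e$. For the diagonal connection $u\oplus u^{-1}$, by \cite{AMV},
$$\cD_L=C\,\|\theta(e+u)\|^2\,\|\theta(e-u)\|^2,$$
where $\|\theta\|$ is the usual translation invariant norm of the Riemann theta function. The addition formula reads $\theta(e+u)\theta(e-u)=\sum_j\Theta_j(e)\Theta_j(u)$, where $\Theta_j$ are the $2^g$ theta functions of order two. Hence the restrictions of the functions $\cD$ to diagonal connections form the $4^g$-dimensional space spanned by the pointwise Hermitian products $(\Theta_j,\Theta_l)(u)$.

By lemma \ref{twist}, the element of $\mathcal B\otimes\overline{\mathcal B}$ defined by $\cD$ determines $\cD$ on all flat connections. Comparing dimensions, we see that every element occurs, and that the values on diagonal connections determine those on all flat connections.

The characters with values $\pm1$ act by translations by points of order two. The corresponding projective action on the span of the $\Theta_j$ is irreducible \cite{Mu}. By Schur's lemma the only invariant combination, up to a scalar, is $\sum_j\|\Theta_j\|^2$, which vanishes nowhere. By continuity in $L$, the restriction of $\sum_\sigma\cD_\sigma$ to flat connections belongs to our finite dimensional space. It is invariant and non-zero, which proves the last assertion. \qed

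\subsection{Proof of theorem \ref{thm1}}
Start with any subsequence of values of $n$. We pass to further subsequences without comment. By lemma \ref{variation}, the functions $\Gamma_n$ for $\nabla_0$ converge locally uniformly to continuous functions $\Gamma$, for a countable basis of systems of disks. So all the variations $W_n(\nabla_0;\alpha_1,\dots,\alpha_r)$ converge.

The complement $U_h$ of the horizontal sides of the unit squares is a union of open cylinders. The same is true of the complement $U_v$ of the vertical sides. We first show that the limiting variations are represented on $U_h$ by a system satisfying (1)--(3).

Choose a closed subcylinder, with an even number $M_l$ of rows, at a fixed positive distance from the boundary of each cylinder of $U_h$. Let $\Sigma^\circ$ be the rest of the surface. For a connection that is trivial on $\Sigma^\circ$,
\begin{equation}\label{pairing}
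W_n=\big\langle w_n,\textstyle\bigotimes_l\mathcal T_l\big\rangle.
\end{equation}
Here $\mathcal T_l$ is the product of the normalized row operators and vertical transports in the $l$th subcylinder, and the pairing is the Hilbert-Schmidt product. The vector $w_n$ is the contraction of the tensors in $\Sigma^\circ$, multiplied by the normalizing factors.

The number $Z_n^2\,\|w_n\|^2\prod_l\Tr\tau(1)^{2M_l}$ is the partition function of the disjoint union of the doubles of $\Sigma^\circ$ and of the subcylinders. This surface is obtained from $\Sigma$ and its mirror image by cutting and regluing. Lemmas \ref{reglue} and \ref{trace} give $\|w_n\|\leq C$. So we may assume that $w_n$ converges weakly to a vector $w$.

Apply (\ref{pairing}) to $\nabla_0+\sum t_ja_jX_j$, where the $a_j$ are elementary forms in disjoint disks inside the subcylinders and the heights defining them are distinct. Each $\mathcal T_l$ is a finite product of operators $\tau_a(1)^M$ and $U_N(\gamma)$, beginning and ending with powers of $\tau(1)$. By lemma \ref{semigroup} it converges in the Hilbert-Schmidt norm. By lemma \ref{variation} we may differentiate after taking the limit.

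Use Duhamel's formula, which is justified by the relative bounds on $J$ and $\bar J$. The last term of (\ref{Ha}) does not contribute to the mixed derivative, since the supports are disjoint. A form $\alpha_xdx+\alpha_ydy$ inserts the operator $i(J-\bar J)(\alpha_x)-(J+\bar J)(\alpha_y)$, integrated over the height. The result is (\ref{represent}), with
$$\bJ^X(z)=-2\pi i\sum_mJ_m(X)e^{2\pi imz}\,dz,\qquad\bar\bJ^X(z)=2\pi i\sum_m\bar J_m(X)e^{-2\pi im\bar z}\,d\bar z.$$
On a subcylinder $0\leq y\leq s$, these operators are multiplied in order of height and preceded by $e^{-2\pi s\sH}$. The brackets denote the pairing with $w$.

Commute the negative modes to the left of $e^{-2\pi s\sH}$ and the remaining modes to the right. The reordered series converge in the Hilbert-Schmidt norm whenever all heights lie in $(0,s)$, by the polynomial bounds on the modes. The commutators sum to rational functions of the $e^{2\pi iz_j}$, or of their conjugates. As usual, the affine relations then give the symmetry and properties (1) and (2). Property (3) holds in every integrable module of level one \cite{Ka}.

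Smooth forms $f(x)b(y)dx$ and $f(x)b(y)dy$ are averages of elementary ones, and they span a $C^1$-dense subspace. So (\ref{Gamma}) extends (\ref{represent}) to all smooth forms in the subcylinders. Exhausting $U_h$, we obtain a system on $U_h$. Rotating the surface by a right angle gives a system on $U_v$. The two agree on $U_h\cap U_v$, because they represent the same variations.

Now keep $z_2,\dots,z_r$ near $z_0$. The brackets are then defined for $z_1\in U_h\cup U_v$, which is the complement of the corners. Integrate the other variables against test forms. Near a corner, the resulting function $\Gamma(z_1)$ is continuous. Away from the corner it is harmonic, since its differential is the sum of a holomorphic and an antiholomorphic form. So it is harmonic at the corner too, and the brackets extend across the corners. Hence they define an element of $\mathcal B\otimes\overline{\mathcal B}$. By lemma \ref{fermions}, some $\cD$ defines the same element.

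The limiting system and the system of $\cD$ agree near $z_0$. The set of tuples of distinct points in $U_h^r\cup U_v^r$ is connected, so by analytic continuation they agree on all of it. To include the sides and corners of the squares, write the variations of $\cD$ in the form (\ref{Gamma}), with a smooth function $\Gamma'$. The mixed difference of $\Gamma-\Gamma'$ over $r$ segments vanishes if each segment lies in an open square. By continuity and additivity it vanishes for all segments in the disks. Since $\int da_j=0$, it follows that
$$W_n(\nabla_0;\alpha_1,\dots,\alpha_r)\longrightarrow\cD(\nabla_0;\alpha_1,\dots,\alpha_r)$$
for all $r\geq0$ and all smooth forms with disjoint supports.

By lemma \ref{twist}, $W_n(\nabla)\to\cD(\nabla)$ for every flat $\nabla$. Since $S(H)$ is a boundary, $W_n$ is unchanged when the holonomy is multiplied by a character with values $\pm1$. Also $W_n(\nabla_0)=1$. Lemma \ref{fermions} identifies the limit as $W$. The initial subsequence was arbitrary, so theorem \ref{thm1} is proved. \qed

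\section{Multicurves and the graph polynomial}\label{multicurves}

For a multicurve $S$, let $t_S=\prod_{\ell\in S}\tr\rho(\ell)$. These functions form a basis of the coordinate ring of the $SL_2(\mathbb C)$ character variety $\mathcal X$ of $\Sigma$ \cite{CM}. We need their independence for infinite sums.

\begin{lemma}\label{unique}\sl
If $\nu$ is rapidly decreasing and $\sum_S\nu(S)\,t_S$ vanishes on all $SU(2)$ representations, then $\nu=0$.
\end{lemma}

{\em Proof.} Suppose $S$ consists of $m_j$ copies of distinct curves $\ell_j$. The corresponding {\em bracelet} is $\prod_j\mathsf T_{m_j}(\pm\tr\rho(\ell_j))$. Here $\mathsf T_m(u+u^{-1})=u^m+u^{-m}$, and the signs are chosen to make the traces positive at a fixed lift $\rho_0$ of a Fuchsian representation. D. Thurston \cite{Th} proved that the bracelets form a basis with non-negative structure constants. Therefore
$$\Big\|\sum_bc_b\,b\Big\|=\sum_b|c_b|\,b(\rho_0)$$
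is a submultiplicative norm on the coordinate ring. The coefficient of a fixed $t_S$ in a bracelet grows at most polynomially in the $m_j$, while $b(\rho_0)$ grows exponentially. So each such coefficient is a continuous functional for this norm.

On a compact subset of $\mathcal X$ one has $|t_S|\leq e^{C\,{\rm length}(S)}$. Hence the partial sums $f_q$ of our series converge locally uniformly to a holomorphic function. It is identically zero, because $\mathcal X$ is irreducible and the irreducible $SU(2)$ characters form a totally real submanifold of maximal dimension.

Embed $\mathcal X$ in $\mathbb C^d$ by generators $x_1,\dots,x_d$ of its coordinate ring. By Cartan's theorem B and the open mapping theorem, the $f_q$ extend to entire functions $\hat f_q$ that tend to zero locally uniformly. Substitute $x_1,\dots,x_d$ into their power series in the completed normed ring. The results tend to zero. They are equal to $f_q$, since an entire function vanishing on $\mathcal X$ lies in the ideal generated by the polynomial equations of $\mathcal X$. Thus $\|f_q\|\to0$, and every $\nu(S)$ vanishes. \qed

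\begin{lemma}\label{colors}\sl
The $\mathbb P_n$-probabilities of the two colorings of a given multicurve differ by $o(1)$.
\end{lemma}

{\em Proof.} The map $H\mapsto H^*$ preserves the loops and exchanges the two sides. So it suffices to show that the laws of the colored multicurve for $G_n$ and for $G_n^*$ are asymptotically equal. We may use the random cluster measures, since $s(H)$ is determined by the colored multicurve.

Horizontal translation by $1/n$ identifies $G_n$ with $G^*_n$ outside holes of radius $O(1/n)$ at the corners, and it preserves isotopy classes. On this common graph, both measures are dominated by the measure $\phi^1$ in which each hole is wired. Couple either of them monotonically with $\phi^1$, revealing the clusters of the holes in the $\phi^1$ configuration one edge at a time. By $(*)$, with probability $1-o(1)$ these clusters stay in small fixed disks. They are then surrounded by circuits of the dual subgraph in both configurations. The conditional laws outside the circuits are the same, so the configurations may be taken equal there. In this case the colored multicurves coincide. \qed

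{\em Proof of theorem \ref{thm2}.} By lemma \ref{tails}(2), the laws of the multicurve are tight and every subsequential limit is rapidly decreasing. By theorem \ref{thm1}, each limit satisfies (\ref{expansion}). Lemma \ref{unique} shows that there is only one such function $p$, so the laws converge. The definition of $W$ does not involve the tiling, and hence two tilings of the same Riemann surface give the same $p$. Lemma \ref{colors} gives the probabilities $p(S)/2$.

The subgroup $V(H)$ and the numbers $s(H)$, $s^\perp(H)$ are not affected by changes inside disks. Thus $V(H)$ is the image of the homology of the black side, and $s(H)/2$, $s^\perp(H)/2$ are the genera of the black and white sides. By (\ref{Ptilde}) and (\ref{Euler}),
$$\widetilde P_{G_n}(2,2)=\frac{Z_n}2\;\mathbb E_n\Big(2^{-r(S(H))}\,[V(H)]\Big).$$
This gives the limits of the two polynomials. The statement about $\phi_n$ follows by inserting the factor $2^{s(H)}$. \qed

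\begin{thebibliography}{DKKMT}

\bibitem[Af]{Af} I. Affleck, {\em Critical behavior of two-dimensional systems with continuous symmetries}, Phys. Rev. Lett. 55 (1985), 1355--1358.

\bibitem[AMV]{AMV} L. Alvarez-Gaum\'e, G. Moore and C. Vafa, {\em Theta functions, modular invariance, and strings}, Comm. Math. Phys. 106 (1986), 1--40.

\bibitem[Ar]{Ar} L.-P. Arguin, {\em Homology of Fortuin-Kasteleyn clusters of Potts models on the torus}, J. Stat. Phys. 109 (2002), 301--310.

\bibitem[A1]{A1} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, {\em Conformal invariance of the six-vertex model's height function}, arXiv:2610.07454.

\bibitem[A2]{A2} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, {\em Conformal invariance of the planar four-state Potts model and its random-cluster representation}, arXiv:2610.08507.

\bibitem[Ba]{Ba} M. Basok, {\em Dimers on Riemann surfaces and compactified free field}, preprint (2023).

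\bibitem[BC]{BC} M. Basok and D. Chelkak, {\em Tau-functions \`a la Dub\'edat and probabilities of cylindrical events for double-dimers and CLE(4)}, J. Eur. Math. Soc. 23 (2021), 2787--2832.

\bibitem[BLZ]{BLZ} V. Bazhanov, S. Lukyanov and A. Zamolodchikov, {\em Integrable structure of conformal field theory, quantum KdV theory and thermodynamic Bethe ansatz}, Comm. Math. Phys. 177 (1996), 381--398.

\bibitem[Be]{Be} A. Beauville, {\em Conformal blocks, fusion rules and the Verlinde formula}, Israel Math. Conf. Proc. 9 (1996), 75--96.

\bibitem[BLR]{BLR} N. Berestycki, B. Laslier and G. Ray, {\em Dimers on Riemann surfaces, II: conformal invariance and scaling limit}, Probab. Math. Phys. 5 (2024).

\bibitem[CM]{CM} L. Charles and J. March\'e, {\em Multicurves and regular functions on the representation variety of a surface in SU(2)}, Comment. Math. Helv. 87 (2012), 409--431.

\bibitem[DSZ]{DSZ} P. Di Francesco, H. Saleur and J.-B. Zuber, {\em Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models}, J. Stat. Phys. 49 (1987), 57--79.

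\bibitem[Du]{Du} J. Dub\'edat, {\em Double dimers, conformal loop ensembles and isomonodromic deformations}, J. Eur. Math. Soc. 21 (2019), 1--54.

\bibitem[DKKMT]{DKKMT} H. Duminil-Copin, K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia, {\em On the six-vertex model's free energy}, Comm. Math. Phys. 395 (2022), 1383--1430.

\bibitem[DKLM]{DKLM} H. Duminil-Copin, K. Kozlowski, P. Lammers and I. Manolescu, {\em Gaussian free field convergence of the six-vertex model with $-1\leq\Delta\leq-\frac12$}, arXiv:2603.06268.

\bibitem[DST]{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion, {\em Continuity of the phase transition for planar random-cluster and Potts models with $1\leq q\leq4$}, Comm. Math. Phys. 349 (2017), 47--107.

\bibitem[Er]{Er} P. Erd\H{o}s, {\em On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945), 898--902.

\bibitem[Ga]{Ga} H. Garland, {\em The arithmetic theory of loop groups}, Publ. Math. IH\'ES 52 (1980), 5--136.

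\bibitem[GX]{GX} W. Goldman and E. Xia, {\em Ergodicity of mapping class group actions on SU(2)-character varieties}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 591--608.

\bibitem[GW]{GW} R. Goodman and N. Wallach, {\em Structure and unitary cocycle representations of loop groups and the group of diffeomorphisms of the circle}, J. Reine Angew. Math. 347 (1984), 69--133.

\bibitem[Gr]{Gr} G. Grimmett, {\em The random-cluster model}, Springer, 2006.

\bibitem[Ka]{Ka} V. Kac, {\em Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem[KK]{KK} A. Kassel and R. Kenyon, {\em Random curves on surfaces induced from the Laplacian determinant}, Ann. Probab. 45 (2017), 932--964.

\bibitem[Ke]{Ke} R. Kenyon, {\em Conformal invariance of loops in the double-dimer model}, Comm. Math. Phys. 326 (2014), 477--497.

\bibitem[KR]{KR} A. Kirillov and N. Reshetikhin, {\em Exact solution of the integrable XXZ Heisenberg model with arbitrary spin. I}, J. Phys. A 20 (1987), 1565--1585.

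\bibitem[KP]{KP} A. Kl\"umper and P. Pearce, {\em Conformal weights of RSOS lattice models and their fusion hierarchies}, Physica A 183 (1992), 304--350.

\bibitem[Kr]{Kr} V. Krushkal, {\em Graphs, links, and duality on surfaces}, Combin. Probab. Comput. 20 (2011), 267--287.

\bibitem[KRS]{KRS} P. Kulish, N. Reshetikhin and E. Sklyanin, {\em Yang-Baxter equation and representation theory: I}, Lett. Math. Phys. 5 (1981), 393--403.

\bibitem[LPS]{LPS} R. Langlands, P. Pouliot and Y. Saint-Aubin, {\em Conformal invariance in two-dimensional percolation}, Bull. Amer. Math. Soc. 30 (1994), 1--61.

\bibitem[Li]{Li} E. Lieb, {\em Exact solution of the F model of an antiferroelectric}, Phys. Rev. Lett. 18 (1967), 1046--1048.

\bibitem[Mu]{Mu} D. Mumford, {\em On the equations defining abelian varieties. I}, Invent. Math. 1 (1966), 287--354.

\bibitem[O]{O} OpenAI, {\em Conformal limits of critical square-lattice random-cluster interfaces}, preprint (2026), github.com/openai/math.

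\bibitem[Pi]{Pi} H. Pinson, {\em Critical percolation on the torus}, J. Stat. Phys. 75 (1994), 1167--1177.

\bibitem[PS]{PS} A. Pressley and G. Segal, {\em Loop groups}, Oxford Univ. Press, 1986.

\bibitem[Qu]{Qu} D. Quillen, {\em Determinants of Cauchy-Riemann operators over a Riemann surface}, Funct. Anal. Appl. 19 (1985), 31--34.

\bibitem[Th]{Th} D. Thurston, {\em Positive basis for surface skein algebras}, Proc. Natl. Acad. Sci. USA 111 (2014), 9725--9732.

\bibitem[TUY]{TUY} A. Tsuchiya, K. Ueno and Y. Yamada, {\em Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. 19 (1989), 459--566.

\bibitem[Wi]{Wi} E. Witten, {\em On holomorphic factorization of WZW and coset models}, Comm. Math. Phys. 144 (1992), 189--212.

\end{thebibliography}

\end{document}
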